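\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{times}
\usepackage{a4wide}
\usepackage{url, hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The non-symmetric Banach--Mazur compactum \\ has linear diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any two convex bodies $K_1, K_2 \subseteq \RR^n$, with no symmetry assumed, satisfy
$$ d_{BM}(K_1,K_2) \leq 12 n. $$
The diameter of the Banach--Mazur compactum therefore lies between $n$ and $12n$. This removes the logarithmic factors from the bound $Cn\log^4 n$ of Bizeul and Klartag and from the later bound $C n \log n$ of Bizeul. We also find the largest possible order of their partial containment distance: we have
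$$ d_{PC}(K_1,K_2) \leq C \log n, $$
and the simplex and the cube attain this bound up to a universal constant.

\medskip
The proof of the linear bound is elementary. We maximize a determinant over the affine maps that send $K_1$ into $K_2$ up to a variable dilation, with an exponential penalty on the dilation. We then compare the maximizer with rank-one perturbations that are large enough to reverse its orientation.
\end{abstract}

\section{Introduction}

\subsection{Main results}

Fix $n \geq 2$, and let $K_1, K_2 \subseteq \RR^n$ be convex bodies, that is, compact convex sets with interior points. Their Banach--Mazur distance is
$$ d_{BM}(K_1,K_2) = \inf \left\{ \lambda \geq 1 \, ; \, y + K_2 \subseteq T(x + K_1) \subseteq \lambda (y + K_2) \right\}, $$
where $T$ ranges over the invertible linear maps of $\RR^n$ and $x,y$ range over $\RR^n$. We are interested in the diameter
$$ D_n = \sup_{K_1,K_2 \subseteq \RR^n} d_{BM}(K_1,K_2). $$
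By John's theorem \cite{J}, every convex body is within distance $n$ of the Euclidean ball, and the simplex is at distance exactly $n$. Hence $n \leq D_n \leq n^2$. For two centrally-symmetric bodies John's theorem gives the upper bound $n$, and Gluskin \cite{glu} proved that this order is attained. Gordon, Litvak, Meyer and Pajor \cite{GLMP} showed that any two convex bodies have affine images with
\begin{equation}
\tilde K_1 \subseteq \tilde K_2 \subseteq -n \tilde K_1. \label{eq_glmp}
\end{equation}
This gives $d_{BM}(K_1,K_2) \leq n$ as soon as one of the bodies is centrally-symmetric. In general, removing the minus sign from (\ref{eq_glmp}) may cost a second factor of $n$.

\medskip
Rudelson \cite{rudelson} proved that $D_n \leq C n^{4/3} \log^{9} n$. The correct power of $n$ was found by Bizeul and Klartag \cite{BK}, who obtained $D_n \leq C n \log^4 n$ by placing both bodies in isotropic position and rotating one of them at random. They also observed that the exponent $4$ can be lowered to $7/2$. Bizeul \cite{biz} then established the optimal mean-width estimate in isotropic position and deduced that
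\begin{equation}
D_n \leq C n \log n. \label{eq_biz}
\end{equation}
To our knowledge (\ref{eq_biz}) is the best asymptotic bound to date. The best bound with explicit constants, roughly $n^2 - n + 1/2$, is due to Brandenberg, Gonz\'alez Merino and Grundbacher \cite{BGG}. See Lassak and Szarek \cite{LS} for a survey. Our main result determines the order of magnitude of $D_n$.

\begin{theorem} \label{thm_main}
Every pair of convex bodies $K_1, K_2 \subseteq \RR^n$ satisfies
$$ d_{BM}(K_1,K_2) \leq (6 + 4\sqrt{2}) \, n. $$
In particular, $n \leq D_n \leq 12 n$.
\end{theorem}

Theorem \ref{thm_main} also improves on the explicit bound of \cite{BGG} for all $n \geq 13$. We do not determine the best constant; see Remark \ref{rem_constant}. The theorem is a consequence of the following statement, in which a single position serves for both signs of the homothety.

\begin{theorem} \label{thm_signs}
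Let $K_1, K_2 \subseteq \RR^n$ be convex bodies, with the origin in the interior of $K_2$. Then there exist an invertible affine image $\tilde K_1$ of $K_1$ and a point $p \in \tilde K_1$ such that
$$ \tilde K_1 \subseteq K_2 \subseteq (6 + 4 \sqrt 2) n \, (\tilde K_1 - p) \qquad \text{and} \qquad K_2 \subseteq -2n \, (\tilde K_1 - p). $$
Consequently $K_2 - K_2 \subseteq 14 n \, (\tilde K_1 - p)$.
\end{theorem}

Bizeul and Klartag \cite{BK} also introduced the {\it partial containment distance} $d_{PC}(K_1,K_2)$. It is the infimum of those $\lambda \geq 1$ for which some invertible affine image $\tilde K_1$ of $K_1$ and some translate $\tilde K_2$ of $K_2$ satisfy
\begin{equation}
\frac{\Vol_n(\sqrt{\lambda} \tilde K_2 \cap \tilde K_1)}{\Vol_n(\tilde K_1)} \geq 0.99
\qquad \text{and} \qquad
\frac{\Vol_n(\sqrt{\lambda} \tilde K_1 \cap \tilde K_2)}{\Vol_n(\tilde K_2)} \geq 0.99.
\label{eq_pc}
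\end{equation}
They proved that this distance is at most $C \log^4 n$, and that it is at least $c \sqrt{\log n}$ for the cube and the ball. With the sharp Gaussian comparison now available (see \cite[Theorem 1.2]{biz}), their argument gives the upper bound $C \log^2 n$. The true order lies strictly between these estimates.

\begin{theorem} \label{thm_pc}
Every pair of convex bodies $K_1, K_2 \subseteq \RR^n$ satisfies
\begin{equation} d_{PC}(K_1,K_2) \leq C \log n. \label{eq_pc_upper} \end{equation}
On the other hand, if $\Delta^n \subseteq \RR^n$ is a simplex, then
\begin{equation} d_{PC}(\Delta^n, [-1,1]^n) \geq c \log n. \label{eq_pc_lower} \end{equation}
The constants $C, c > 0$ are universal.
\end{theorem}

The upper bound (\ref{eq_pc_upper}) follows quickly from the mean-norm estimate of \cite{BK} and a random rotation. The substance of Theorem \ref{thm_pc} is the lower bound (\ref{eq_pc_lower}), which has to rule out every affine position.

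\subsection{A weighted maximal-volume position}

The proof of (\ref{eq_biz}) rests on bounds for the mean norm $M$ and the mean width $M^*$. These bounds cannot be improved, since $M M^* \geq c \log n$ in every position of the simplex, by Banaszczyk, Litvak, Pajor and Szarek \cite{BLPS}. We return instead to the variational method behind (\ref{eq_glmp}), and change the extremal problem.

\medskip
Let $K, L \subseteq \RR^n$ be convex bodies with the origin in the interior of $L$, and write $\| x \|_L = \inf \{ t > 0 \, ; \, x \in tL \}$. Consider an affine map $F(x) = Ax + b$ from $\RR^n$ to itself and an affine function $f: \RR^n \to \RR$. We call the pair $(F,f)$ {\it admissible} if
\begin{equation}
\| F(x) \|_L \leq f(x) \qquad \text{for all } x \in K, \label{eq_adm}
\end{equation}
and we set
$$ J(F,f) = \frac{|\det A|}{\int_K e^{f(x)} dx}. $$
If only constant functions $f$ were allowed, then maximizing $J$ would amount to finding the largest affine image of $K$ inside $L$.

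\begin{theorem} \label{thm_extremal}
The functional $J$ attains a positive maximum on the set of admissible pairs. Let $(F,f)$ be any maximizer, let $A$ be the linear part of $F$, and let
$$ a = \frac{\int_K x e^{f(x)} dx}{\int_K e^{f(x)} dx}. $$
Then
\begin{equation} F(K) \subseteq 2n L, \label{eq_inner} \end{equation}
and
\begin{equation} L \subseteq (3 + 2\sqrt 2) \, A(K-a), \qquad \quad L \subseteq -A(K-a). \label{eq_outer} \end{equation}
\end{theorem}

The reason for letting $f$ vary is the following. If $z \in L$ and $w$ is an affine function that is non-negative on $K$, then $(F + wz, f + w)$ is admissible whenever $(F,f)$ is. Infinitesimal perturbations of this kind give the negative homothety in (\ref{eq_outer}), much as in (\ref{eq_glmp}). Now, the determinant is an {\it affine} function of $w$. If it decreases quickly in some direction, then it soon passes through zero and becomes large in absolute value. Log-concavity shows that the denominator of $J$ grows by only a bounded factor in the meantime. This cannot happen at a global maximum, and the positive homothety follows.

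\medskip
Several earlier ideas enter this argument. Maximizing a determinant goes back to John \cite{J}, and to Lewis \cite{lewis} and \cite{GLMP} for general pairs of bodies. Orientation-reversing competitors are implicit in the bound $d_{BM}(\Delta^n, L) \leq n+2$ of Lagarias and Ziegler \cite{LZ} and Lassak \cite{lassak}, where one vertex of a simplex of maximal volume is replaced by an arbitrary point of $L$. Our perturbation is a substitute for moving one vertex when $K$ is not a simplex. The denominator of $J$ is the Laplace transform of $K$, which was used for the slicing problem by Klartag \cite{klartag} and which defines the entropic barrier of Bubeck and Eldan \cite{BE}. Controlling rank-one updates by a potential is in the spirit of Batson, Spielman and Srivastava \cite{BSS}; see Saunderson \cite{saunderson} and Friedland \cite{friedland} for sparsification in general convex cones.

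\medskip
Section \ref{sec_background} contains the two classical facts about log-concave measures that we need. In Section \ref{sec_extremal} we prove Theorem \ref{thm_extremal}. In Section \ref{sec_distances} we deduce Theorems \ref{thm_main} and \ref{thm_signs}, and then prove Theorem \ref{thm_pc}, which is independent of the rest of the paper.

\medskip
We denote the Euclidean norm and scalar product by $|\cdot|$ and $\langle \cdot, \cdot \rangle$, and the unit ball of the norm $\| \cdot \|_q$ in $\RR^d$ by $B_q^d$. The operator $z \otimes y$ maps $x$ to $\langle x, y \rangle z$, and $\| \cdot \|_{HS}$ is the Hilbert--Schmidt norm. The letters $C, c, C'$ stand for positive universal constants, not necessarily the same at each occurrence.

\section{Background on exponential tilts}
\label{sec_background}

Let $K \subseteq \RR^n$ be a convex body and let $f$ be an affine function on $\RR^n$. Write $\mu_f$ for the probability measure on $K$ whose density is proportional to $e^f$, and $a_f$ for its barycenter. The point $a_f$ lies in the interior of $K$, and $\int w \, d\mu_f = w(a_f)$ for every affine function $w$.

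\medskip
Inequality (\ref{eq_max}) below is a special case of a theorem of Fradelizi \cite{fradelizi}. We include the short proof.

\begin{lemma} \label{lem_max}
For any affine function $f$,
\begin{equation} \max_K f \leq f(a_f) + n. \label{eq_max} \end{equation}
If in addition $f \geq 0$ on $K$, then
\begin{equation} \int_K e^{f} \geq 2^{-n} \, \Vol_n(K) \exp \left( \frac12 \max_K f \right). \label{eq_coercive} \end{equation}
\end{lemma}

\begin{proof}
Let $x_0 \in K$ be a point where $f$ attains its maximum. For $0 < t \leq 1$ the set $(1-t) x_0 + tK$ is contained in $K$. Integrating $e^f$ over this set and changing variables, we obtain
\begin{equation}
t^n \int_K e^{(1-t) f(x_0) + t f(x)} dx \leq \int_K e^{f(x)} dx. \label{eq_shrink}
\end{equation}
Equality holds at $t = 1$, so the logarithmic derivative of the left-hand side at $t=1$ is non-negative. This derivative equals $n + f(a_f) - f(x_0)$, which proves (\ref{eq_max}). For (\ref{eq_coercive}), put $t = 1/2$ in (\ref{eq_shrink}) and use $f \geq 0$.
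\end{proof}

The second fact is the comparison of a log-concave tail with the exponential tail of the same mean; see Barlow, Marshall and Proschan \cite{BMP}. What matters for us is that the bound depends only on the mean of $w$, and not on its maximum over $K$.

\begin{lemma} \label{lem_exp}
Let $w$ be an affine function that is non-negative on $K$, and suppose that $s = w(a_f)$ belongs to $(0,1)$. Then
$$ \int_K e^{w} d\mu_f \leq \frac{1}{1-s}. $$
\end{lemma}

\begin{proof}
For $t \geq 0$ let $S(t) = \mu_f( \{ w \geq t \} )$. The function of $(x,t)$ that equals $e^{f(x)}$ on the convex set $\{ (x,t) \, ; \, x \in K, \, w(x) \geq t \}$ and vanishes elsewhere is log-concave. Marginals of log-concave functions are log-concave (Pr\'ekopa \cite{prekopa}), and hence so is $S$. Since $w \geq 0$ on $K$,
\begin{equation}
S(0) = 1 \qquad \text{and} \qquad \int_0^\infty S(t) dt = s = \int_0^\infty e^{-t/s} dt. \label{eq_mean}
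\end{equation}
The function $\log S(t) + t/s$ is concave, vanishes at $t = 0$, and equals $-\infty$ for large $t$. Thus there is $t_0 \in [0,\infty)$ such that $S(t) \geq e^{-t/s}$ for $t < t_0$ and $S(t) \leq e^{-t/s}$ for $t > t_0$. By (\ref{eq_mean}),
$$ \int_0^\infty e^t \left( S(t) - e^{-t/s} \right) dt = \int_0^\infty (e^t - e^{t_0}) \left( S(t) - e^{-t/s} \right) dt \leq 0. $$
Therefore
\[ \int_K e^w d\mu_f = 1 + \int_0^\infty e^t S(t) dt \leq 1 + \int_0^\infty e^{t - t/s} dt = \frac{1}{1-s}. \qedhere \]
\end{proof}

\section{Maximizing the weighted determinant}
\label{sec_extremal}

Throughout this section $K, L \subseteq \RR^n$ are convex bodies and the origin is an interior point of $L$. The gauge $\| \cdot \|_L$ is then continuous, non-negative, subadditive and positively homogeneous.

\begin{lemma} \label{lem_exist}
The functional $J$ attains a positive maximum on the set of admissible pairs.
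\end{lemma}

\begin{proof}
The identity map together with a large constant function is an admissible pair with $J > 0$. Let $(F,f)$ be any admissible pair and put $m = \max_K f$. By (\ref{eq_adm}),
\begin{equation} 0 \leq f \leq m \ \text{ on } K \qquad \text{and} \qquad F(K) \subseteq mL. \label{eq_bounded} \end{equation}
In particular $|\det A| \, \Vol_n(K) \leq m^n \Vol_n(L)$. Together with (\ref{eq_coercive}) this gives
$$ J(F,f) \leq (2m)^n e^{-m/2} \, \frac{\Vol_n(L)}{\Vol_n(K)^2}, $$
which tends to zero as $m \to \infty$. The supremum of $J$ is therefore unchanged if we require $m \leq m_0$, for a suitable $m_0$. The admissible pairs with $m \leq m_0$ form a closed subset of a finite-dimensional space. This subset is bounded by (\ref{eq_bounded}), because $K$ has interior points. Since $J$ is continuous, the supremum is attained.
\end{proof}

From now on we fix a maximizer $(F,f)$, with $F(x) = Ax + b$, and abbreviate $a = a_f$. The map $A$ is invertible, since $J(F,f) > 0$. We first compare the maximizer with its dilates.

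\begin{lemma} \label{lem_scale}
We have $f(a) = n$ and $\max_K f \leq 2n$.
\end{lemma}

\begin{proof}
The pair $(tF, tf)$ is admissible for every $t > 0$. Hence the function
$$ t \mapsto n \log t - \log \int_K e^{tf} $$
has a maximum at $t = 1$. Its derivative there is $n - f(a)$, so $f(a) = n$. The second assertion now follows from (\ref{eq_max}).
\end{proof}

Next we compare it with rank-one perturbations. Recall that the polar body $(K-a)^\circ$ consists of all $y \in \RR^n$ such that $\langle x - a, y \rangle \leq 1$ for every $x \in K$.

\begin{proposition} \label{prop_rank_one}
For any $z \in L$ and $y \in (K-a)^\circ$,
$$ -1 \leq \langle A^{-1} z, y \rangle \leq 3 + 2 \sqrt 2. $$
\end{proposition}

\begin{proof}
Denote $\rho = \langle A^{-1} z, y \rangle$. Fix $0 < s < 1$ and define
$$ w(x) = s \left( 1 - \langle x - a, y \rangle \right). $$
This affine function is non-negative on $K$, and $w(a) = s$. Set
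$$ \tilde F(x) = F(x) + w(x) z, \qquad \tilde f(x) = f(x) + w(x). $$
The pair $(\tilde F, \tilde f)$ is admissible. Indeed, for $x \in K$ we have $w(x) \geq 0$, and so
$$ \| \tilde F(x) \|_L \leq \| F(x) \|_L + w(x) \| z \|_L \leq f(x) + w(x). $$
The linear part of $\tilde F$ is $A - s \, z \otimes y$, and
$$ \det (A - s \, z \otimes y) = \det A \cdot \det \left( \id - s \, (A^{-1} z) \otimes y \right) = (1 - s \rho) \det A. $$
The inequality $J(\tilde F, \tilde f) \leq J(F,f)$ and Lemma \ref{lem_exp} thus give
\begin{equation}
|1 - s \rho| \leq \frac{\int_K e^{f + w}}{\int_K e^f} = \int_K e^w d\mu_f \leq \frac{1}{1-s}. \label{eq_key}
\end{equation}
Equivalently, for every $0 < s < 1$,
$$ -\frac{1}{1-s} \leq \rho \leq \frac{2}{s} + \frac{1}{1-s}. $$
On the left we let $s \to 0$. On the right we take $s = 2 - \sqrt 2$, for which the two terms equal $2 + \sqrt 2$ and $1 + \sqrt 2$.
\end{proof}

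\begin{proof}[Proof of Theorem \ref{thm_extremal}]
A maximizer exists by Lemma \ref{lem_exist}. The inclusion (\ref{eq_inner}) follows from (\ref{eq_adm}) and Lemma \ref{lem_scale}. The set $K - a$ is closed and convex and contains the origin, so it is the polar of $(K-a)^\circ$. Hence Proposition \ref{prop_rank_one} says that for every $z \in L$,
$$ A^{-1} z \in (3 + 2\sqrt 2)(K - a) \qquad \text{and} \qquad -A^{-1} z \in K - a. $$
This is (\ref{eq_outer}).
\end{proof}

\section{Estimating the two distances}
\label{sec_distances}

\subsection{The Banach--Mazur distance}

\begin{proof}[Proof of Theorem \ref{thm_signs}]
Apply Theorem \ref{thm_extremal} with $K = K_1$ and $L = K_2$, and set
$$ \tilde K_1 = \frac{F(K_1)}{2n}, \qquad p = \frac{F(a)}{2n} \in \tilde K_1. $$
Then $\tilde K_1 \subseteq K_2$ by (\ref{eq_inner}). Since $A(K_1 - a) = 2n (\tilde K_1 - p)$, the other two inclusions are those in (\ref{eq_outer}). Finally, by convexity,
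$$ K_2 - K_2 \subseteq (8 + 4 \sqrt 2) n \, (\tilde K_1 - p) \subseteq 14 n \, (\tilde K_1 - p), $$
where the last step uses that $\tilde K_1 - p$ contains the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Translate $K_2$ so that the origin is an interior point, and let $\lambda = (6 + 4 \sqrt 2) n$. By Theorem \ref{thm_signs}, the body $K' = \lambda (\tilde K_1 - p)$ satisfies
$$ K_2 \subseteq K' \subseteq \lambda K_2 - \lambda p. $$
Adding the vector $y = -\lambda p / (\lambda - 1)$ to the three sets, we obtain
$$ y + K_2 \subseteq y + K' \subseteq \lambda (y + K_2). $$
Since $y + K'$ is an invertible affine image of $K_1$, we conclude that $d_{BM}(K_1,K_2) \leq \lambda$.
\end{proof}

\begin{remark} \label{rem_constant}
The constant $6 + 4\sqrt 2 = 11.65\ldots$ is not the best possible. If $|\det A|$ is replaced by $|\det A|^{4/3}$ in the definition of $J$, then the proof of Lemma \ref{lem_scale} gives $\max_K f \leq 7n/3$, and (\ref{eq_key}) becomes $|1 - s\rho| \leq (1-s)^{-3/4}$. The choice $s = 2/3$ leads to
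$$ D_n \leq \frac72 \left( 1 + 3^{3/4} \right) n < 11.5 \, n. $$
The inequality $D_n \leq n$ is false in the plane, where the triangle and the regular pentagon are at distance $1 + \sqrt 5/2$ (see \cite[Section 3]{LS}). We have not been able to decide whether $D_n / n \to 1$.
\end{remark}

\begin{remark}
The position in Theorem \ref{thm_extremal} depends on the two bodies jointly, and the center of the homothety need not be the barycenter of either. The results of \cite{BK, biz} hold in isotropic position with the barycenters at the origin, and we do not remove the logarithm from that more restrictive statement.
\end{remark}

\subsection{The partial containment distance}

A convex body is in isotropic position if its uniform probability measure has mean zero and identity covariance. Let $M(K) = \EE \| \Theta \|_K$, where $\Theta$ is uniform on the unit sphere. For the upper bound we use the fact that every convex body $K \subseteq \RR^n$ in isotropic position satisfies
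\begin{equation} M(K) \leq C \sqrt{\frac{\log n}{n}}. \label{eq_M} \end{equation}
This is the estimate of Bizeul and Klartag \cite[Lemma 4.1]{BK}, combined with the dimension-free third-moment bound that Letwin \cite{letwin} obtained by the method of Chen and Klartag \cite{CK}. It is stated in the form (\ref{eq_M}) in \cite[Theorem 1.4]{biz}.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm_pc}]
The distance $d_{PC}$ is unchanged by invertible affine maps of either body, so we place $K_1$ and $K_2$ in isotropic position. Let $X_i$ be uniform in $K_i$, and let $U \in O(n)$ be an independent Haar-distributed matrix. Since $\EE |X_i| \leq \sqrt n$, inequality (\ref{eq_M}) gives
$$ \EE \| U X_1 \|_{K_2} + \EE \| U^{-1} X_2 \|_{K_1} = M(K_2) \, \EE |X_1| + M(K_1) \, \EE |X_2| \leq 2C \sqrt{\log n}. $$
Fix a value of $U$ for which the same bound holds with the expectations taken over $X_1$ and $X_2$ only. By Markov's inequality, (\ref{eq_pc}) holds for $\tilde K_1 = U K_1$, $\tilde K_2 = K_2$ and $\sqrt \lambda = 200 C \sqrt{\log n}$.
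\end{proof}

We turn to the lower bound. In what follows $\eps$ is a vector of independent symmetric signs, and $Z$ is a vector of independent random variables with density $e^{-|t|}/2$. Their dimensions will be clear from the context. We use Borell's lemma \cite[Appendix III]{MS} in the following form: if $X$ is a log-concave random vector and $\| \cdot \|$ is a seminorm with $\PP(\| X \| \leq t) \geq 2/3$, then $\EE \| X \| \leq Ct$. The first step turns the geometric assumption into a factorization of the identity.

\begin{lemma} \label{lem_factor}
Suppose that $d_{PC}(\Delta^n, [-1,1]^n) < \infty$ is approximated by a value $\lambda = r^2$, $r \geq 1$, in the sense that (\ref{eq_pc}) holds for some simplex $\tilde K_1$ and some translate $\tilde K_2$ of $[-1,1]^n$. Let $m = \lfloor n/2 \rfloor$. Then there are matrices $V \in \RR^{n \times m}$ and $W \in \RR^{m \times n}$ with
$$ WV = \id, \qquad \EE \| V Z \|_\infty \leq Cr, \qquad \EE \| W \eps \|_\infty \leq Cr. $$
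\end{lemma}

\begin{proof}
Write $S = \tilde K_1$ and $\tilde K_2 = y + [-1,1]^n$. Let $v_0, \ldots, v_n$ be the vertices of $S$, and let $\xi_j(x) = \langle g_j, x \rangle + c_j$ be the barycentric coordinates. Thus $\xi_j(v_k) = \delta_{jk}$, while $\sum_j g_j = 0$ and $\sum_j c_j = 1$. A point $x$ belongs to $rS$ if and only if $\langle g_j, x \rangle + r c_j \geq 0$ for all $j$.

\medskip
Let $Y$ be uniform in $[-1,1]^n$. By (\ref{eq_pc}) and the symmetry of $Y$, both $y + Y$ and $y - Y$ lie in $rS$ with probability at least $0.98$. On this event,
$$ |\langle g_j, Y \rangle| \leq p_j := \langle g_j, y \rangle + r c_j \qquad \qquad (j = 0, \ldots, n). $$
The numbers $p_j$ are therefore non-negative, and their sum is $r$. Relabel the vertices so that $p_0 \leq \ldots \leq p_n$. Then $p_j \leq r/(n+1-m) \leq 2r/n$ for $j \leq m$. Let $W$ be the matrix with rows $n g_j$, and let $V$ be the matrix with columns $(v_j - v_{j+m})/n$, for $j = 1, \ldots, m$. For $1 \leq j,k \leq m$,
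$$ (WV)_{jk} = \xi_j(v_k) - \xi_j(v_{k+m}) = \delta_{jk}. $$
Moreover $\PP( \| W Y \|_\infty \leq 2r ) \geq 0.98$. The signs of the coordinates of $Y$ are independent of their absolute values, which have mean $1/2$. Jensen's inequality and Borell's lemma thus yield
$$ \EE \| W \eps \|_\infty \leq 2 \, \EE \| W Y \|_\infty \leq Cr. $$

Now let $E_0, \ldots, E_n$ be independent standard exponential random variables, and put $\Sigma = \sum_j E_j$. The random vector $X = \Sigma^{-1} \sum_j E_j v_j$ is uniform in $S$. So is the vector $X'$ obtained by exchanging $E_j$ with $E_{j+m}$ for all $1 \leq j \leq m$. The variables $Z_j = E_j - E_{j+m}$ are independent with density $e^{-|t|}/2$, and
$$ X - X' = \frac{n}{\Sigma} \, V Z. $$
By (\ref{eq_pc}), with probability at least $0.98$ both $X$ and $X'$ lie in $r \tilde K_2$, in which case $\| X - X' \|_\infty \leq 2r$. By Markov's inequality, $\Sigma \leq 20 n$ with probability at least $0.9$. Hence $\PP( \| VZ \|_\infty \leq 40 r ) \geq 0.88$, and Borell's lemma gives $\EE \| VZ \|_\infty \leq Cr$.
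\end{proof}

To exploit this factorization we need two minoration theorems of Talagrand. For a finite set $T \subseteq \RR^d$, let $N(T, D)$ be the least number of translates of $D$ that cover $T$, and set
$$ e(T) = \EE \max_{t \in T} |\langle t, Z \rangle|, \qquad b(T) = \EE \max_{t \in T} |\langle t, \eps \rangle|. $$
The lower bound for exponential processes in \cite{tal} gives, for every $\delta > 0$,
\begin{equation}
\delta \sqrt{\log N(T, \delta B_2^d)} \leq C e(T) \qquad \text{and} \qquad \delta \log N(T, \delta B_\infty^d) \leq C e(T). \label{eq_sud_exp}
\end{equation}
The minoration for Bernoulli processes \cite[Section 4.5]{LT} states that for every $\delta > 0$,
\begin{equation}
\delta \sqrt{\log N \left( T, \, C b(T) B_1^d + \delta B_2^d \right)} \leq C b(T). \label{eq_sud_ber}
\end{equation}

\begin{proposition} \label{prop_trace}
Assume that $n$ exceeds a suitable universal constant, and let $m = \lfloor n/2 \rfloor$. If $V \in \RR^{n \times m}$ and $W \in \RR^{m \times n}$ satisfy $WV = \id$, then
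$$ \EE \| VZ \|_\infty \cdot \EE \| W \eps \|_\infty \geq c \log n. $$
\end{proposition}

\begin{proof}
Denote $\alpha = \EE \| VZ \|_\infty$, $\beta = \EE \| W \eps \|_\infty$ and $q = (\log n)/10$. Apply (\ref{eq_sud_exp}) to the set of rows of $V$. This set is covered by at most $e^q$ Euclidean balls of radius $C\alpha/\sqrt q$, and also by at most $e^q$ translates of $(C \alpha / q) B_\infty^m$. Taking a common refinement, we divide the rows into at most $e^{2q} = n^{1/5}$ classes, each contained in one ball and one cube. Choose a representative in each class and subtract it from all rows of that class. This gives a decomposition
$$ V = V_0 + V_1, $$
where $V_0$ has rank at most $n^{1/5}$ and every row $v$ of $V_1$ satisfies
\begin{equation} |v| \leq \frac{C \alpha}{\sqrt q}, \qquad \| v \|_\infty \leq \frac{C \alpha}{q}. \label{eq_rows_V} \end{equation}
Similarly, (\ref{eq_sud_ber}) applied to the rows of $W$ with $\delta = C\beta/\sqrt q$ gives
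$$ W = W_0 + W_1 + W_2, $$
where $W_0$ has at most $e^q \leq n^{1/5}$ distinct rows, while all rows $w_1$ of $W_1$ and $w_2$ of $W_2$ satisfy
\begin{equation} \| w_1 \|_1 \leq C \beta, \qquad |w_2| \leq \frac{C \beta}{\sqrt q}. \label{eq_rows_W} \end{equation}
We may now write
$$ \id = WV = R + W_1 V_1 + W_2 V_1, $$
where the matrix $R = W V_0 + W_0 V_1$ has rank $k \leq 2 n^{1/5}$. Let $P$ be the orthogonal projection of $\RR^m$ onto the kernel of $R$. Multiplying by $P$ on the right and taking traces,
\begin{equation}
m - k = \Tr[W_1 V_1] - \Tr[W_1 V_1 (\id - P)] + \Tr[W_2 V_1 P]. \label{eq_trace}
\end{equation}
We bound the three terms using (\ref{eq_rows_V}) and (\ref{eq_rows_W}). Every entry of $W_1 V_1$ is at most $C\alpha\beta/q$ in absolute value, so
$$ |\Tr[W_1 V_1]| \leq C n \alpha \beta / q. $$
By the triangle inequality, every row of $W_1 V_1$ has Euclidean norm at most $C \alpha \beta / \sqrt q$. Since $\id - P$ is an orthogonal projection of rank $k$,
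$$ |\Tr[W_1 V_1 (\id - P)]| \leq \sqrt k \, \| W_1 V_1 \|_{HS} \leq C \alpha \beta \sqrt{kn/q}. $$
Finally,
$$ |\Tr[W_2 V_1 P]| \leq \| W_2 \|_{HS} \| V_1 \|_{HS} \leq C n \alpha \beta / q. $$
For large $n$ we have $m - k \geq n/4$ and $k \leq n/q$. Hence (\ref{eq_trace}) implies that $n/4 \leq C' n \alpha \beta / q$, that is, $\alpha \beta \geq c \log n$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm_pc}]
Since $d_{PC} \geq 1$, it suffices to consider large $n$. Suppose that (\ref{eq_pc}) holds with $\lambda = r^2$ for a simplex $\tilde K_1$ and a translate $\tilde K_2$ of the cube. Lemma \ref{lem_factor} and Proposition \ref{prop_trace} give $C^2 r^2 \geq c \log n$. Taking the infimum over all such $\lambda$ proves (\ref{eq_pc_lower}).
\end{proof}

\end{document}
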